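\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand\B{{\mathcal B}}
\newcommand\Co{{\mathcal C}}
\newcommand\G{{\mathcal G}}
\newcommand\Lp{{\mathcal L}}
\newcommand\W{{\mathcal W}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator*{\LIM}{LIM}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Optimal expansions of correlations]{Gibbs measures of finitely
smooth hyperbolic maps: optimal expansions of correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the correlations of Gibbs measures on locally maximal
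hyperbolic sets of $\Co^r$ maps, for every $r>1$ and for observables and
potentials of arbitrary real regularity. The size of the remainder is
given by a pressure formula. For conformal systems, in particular on
surfaces, the formula is exact for generic potentials. For the measure
of maximal entropy we obtain a strictly smaller remainder, and examples
show that this one is optimal too.
\end{abstract}
\maketitle

\section{Introduction}

A H\"older potential on a mixing, locally maximal hyperbolic set has a
unique equilibrium state, which mixes exponentially fast \cite{Bow}.
Smoothness gives more: the correlations are a finite sum of
exponentials, the Ruelle resonances, up to a remainder $O(\sigma^n)$.
For $\Co^\infty$ data $\sigma$ is arbitrarily small. This paper is about
the best value of $\sigma$ when the map is only $\Co^r$.

Coding yields such expansions \cite{Ru87}, but it sees only H\"older
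regularity. The anisotropic spaces of \cite{BKL,GL06,BT07} removed this
obstacle for SRB measures. For other Gibbs measures, the strongest
results that we know are the following two.
\begin{itemize}
\item Gou\"ezel and Liverani \cite[Theorem 1.2]{GL08} treat $\Co^{r-1}$
potentials on the Grassmannian ($\iota=0$) and $\Co^r$ potentials on the
manifold ($\iota=1$). For observables in $\Co^p$ and $\Co^q$ they obtain
any $\sigma>\max(\lambda^{-p},\nu^q)$, where $\lambda$ and $\nu$ are the
weakest rates of expansion and contraction. They need $p$ to be a
positive integer, $q\geq\iota$ and $p+q\leq r-1+\iota$.
\item Baladi and Tsujii \cite{BT08} allow real $p,q$, and replace the
weakest rates by a variational expression, equal to Kitaev's bound
\cite{Ki}. They need $p+q<r-1$, and their operators have $\Co^{r-1}$
weights on the manifold, or act on vector bundles over it. See
\cite{Ba17} for a comparison of the available spaces.
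\end{itemize}
Baladi and Tsujii state their belief that their bound is optimal. The
evidence comes from expanding maps \cite{GuL} and from special examples:
symbolic ones \cite{Ba92}, and horseshoes with explicit determinants,
which J\'ez\'equel \cite{Je} uses to discuss the sharpness of
\cite[Theorem 1.5]{BT08}. For the measure of maximal entropy of an
Anosov map, cohomological arguments locate the largest resonances
\cite{BKiL,Ga}; we know of no expansion that goes past $p+q=r$.

We prove the variational bound for both classes of potentials of
\cite{GL08}, with no restriction on $p,q$. We then improve it for the
measure of maximal entropy, and we prove matching lower bounds.

As in \cite{GL08}, an element of our Banach space assigns a number to a
leaf close to the stable direction and to a test function on that leaf.
We measure its transverse regularity differently. We move the leaf in an
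arbitrary $\Co^r$ family and take the H\"older norm of the resulting
function of one variable. Since no derivative is taken, the exponent can
be any non-integer, and no smoothness is lost. Testing regularity along
curves goes back to Boman \cite{Bom}. The use of a stable and an
unstable seminorm follows \cite{BKL,DL}, and the description of branches
by cross maps follows \cite{Rugh,Ki}. A Markov partition serves only to
label the branches. The argument has four steps.
\begin{enumerate}
\item On a strongly squeezed family of leaves, an element of the space
is close to a polynomial in the parameter (Lemma \ref{lem:squeeze}).
\item In small charts, each branch of a high iterate squeezes every
family. This gives a Lasota--Yorke inequality (Lemma \ref{lem:LY}).
\item The correlations are matrix coefficients of the transfer operator
(Section \ref{sec:spec}).
\item Conversely, a perturbation of the potential at a single scale
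changes the correlations at a single time by a matrix of large rank
(Section \ref{sec:opt}).
\end{enumerate}

\medskip
We now state the results. Let $X$ be a smooth Riemannian manifold, let
$U\subset X$ be open and relatively compact, and let $T\in\Co^r(U,X)$,
$r>1$, be a diffeomorphism onto its image.\footnote{For $\rho>0$, a
function is $\Co^\rho$ if its differentials of order at most
$k=\lceil\rho\rceil-1$ are bounded and the last one is
$(\rho-k)$-H\"older. The norm is the largest of these bounds. For integer
$\rho$ this class contains the usual one. The $\Co^0$ norm is the
supremum norm.} Assume that $\Lambda=\bigcap_{n\in\Z}T^nU$ is compact,
infinite, hyperbolic and topologically mixing. Let $d_u,d_s$ be the
dimensions of $E^u,E^s$, and let $\G$ be the bundle of $d_s$-planes over
$U$. For $0<s\leq r-1+\iota$ we define two classes of real potentials.
\begin{itemize}
\item $\W^0_s=\Co^s(\G)$, with $\bar\phi(x)=\phi(x,E^s(x))$. When $r<2$
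we also ask $\phi$ to be uniformly Lipschitz in the plane. The potential
of the SRB measure is cohomologous to an element of $\W^0_{r-1}$
\cite{GL08}.
\item $\W^1_s=\Co^s(U)$, with $\bar\phi=\phi|_\Lambda$.
\end{itemize}
Let $\mu$ be the equilibrium state of $\bar\phi$ and $P$ its pressure.
For $p,q>0$, let $\sigma_*(p,q)$ be the infimum of the $\sigma>0$ with
the following property. There are $C>0$, a finite dimensional space $F$,
a linear map $M:F\to F$ and continuous linear maps
$\tau_1:\Co^p(U)\to F$, $\tau_2:\Co^q(U)\to F'$ such that, for all
$\psi_1,\psi_2$ and $n\geq0$,
\begin{equation}\label{eq:exp}
\Big|\int\psi_1\cdot\psi_2\circ T^n\dd\mu
-\tau_2(\psi_2)M^n\tau_1(\psi_1)\Big|
\leq C\sigma^n|\psi_1|_{\Co^p}|\psi_2|_{\Co^q}.
\end{equation}

For an ergodic measure $\mu'$ on $\Lambda$, let $\chi^u(\mu')>0$ and
$-\chi^s(\mu')<0$ be the Lyapunov exponents closest to zero. For
$p,q\geq0$ set
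\[
Q(p,q)=\exp\sup_{\mu'}\Big\{h_{\mu'}+\int\bar\phi\dd\mu'-P
-p\chi^u(\mu')-q\chi^s(\mu')\Big\}.
\]
This function is continuous and strictly decreasing in each variable,
and $Q(0,0)=1$. With minima taken over $p,q\geq0$, define
\begin{align*}
R_s&=\min_{p+q=s}\max\{Q(p,0),Q(0,q)\},\qquad R_*=\max\{R^+,R^-\},\\
R^+&=\min_{p+q=r-1}\max\{Q(p+1,0),Q(1,q)\},\\
R^-&=\min_{p+q=r-1}\max\{Q(p,1),Q(0,q+1)\}.
\end{align*}

\begin{thm}\label{thm:upper}
Let $r>1$ and $p,q>0$ be any real numbers.
\begin{enumerate}[(i)]
\item If $\phi\in\W^\iota_s$, then
$\sigma_*(p,q)\leq\max\{Q(p,0),Q(0,q),R_s\}$.
\item If $\phi=0$, then $\sigma_*(p,q)\leq\max\{Q(p,0),Q(0,q),R_*\}$,
and $R_*<R_r$.
\end{enumerate}
In \eqref{eq:exp} with $\sigma<1$, one can choose $M$ with a simple
eigenvalue at $1$ and all other eigenvalues in the open unit disk.
\end{thm}

We have $Q(p,q)\leq\lambda^{-p}\nu^q$, and
$R_s\leq\max\{Q(p,0),Q(0,q)\}$ when $p+q\leq s$. So (i) contains the
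theorem of \cite{GL08}. In terms of
\[
\zeta=\exp\Big(-\frac{\log\lambda\cdot\log\nu^{-1}}
{\log\lambda+\log\nu^{-1}}\Big),
\]
we have $R_s\leq\zeta^s$ and $R_*\leq\max(\lambda^{-1},\nu)\zeta^{r-1}$.
When $\nu=\lambda^{-1}$, the bounds for $\W^0_{r-1}$, for $\W^1_r$ and
for the measure of maximal entropy are therefore
\[
\lambda^{-(r-1)/2},\qquad\lambda^{-r/2},\qquad\lambda^{-(r+1)/2}.
\]
The last one corresponds to $p+q=r+1$, which exceeds the smoothness of
the map.

Call $T$ \emph{conformal} if $DT$ acts by similarities on $E^u$ and on
$E^s$. This always holds on surfaces.

\begin{thm}\label{thm:lower}
Assume that $T$ is conformal.
\begin{enumerate}[(i)]
\item For every H\"older potential and all $p,q>0$,
$\sigma_*(p,q)\geq\max\{Q(p,0),Q(0,q)\}$.
\item Let $\W$ be $\W^\iota_s$, or an affine subspace
$\phi_0+\Co^s(U)$ of it. For $\phi$ in a residual subset of $\W$, and
all $p,q>0$,
\[
\sigma_*(p,q)=\max\{Q(p,0),Q(0,q),R_s\}.
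\]
\end{enumerate}
\end{thm}

Taking for $\phi_0$ the SRB potential and $s=r-1$, we see that the bound
of Kitaev, Baladi and Tsujii is attained by generic positive weights, for
every mixing basic set of a surface map that is not a point. The next
result shows that smoother potentials do not lift the restriction
$s\leq r-1+\iota$, and that $R_*$ cannot be improved.

\begin{thm}\label{thm:ex}
Let $r>1$, $\lambda>2$ and $0<\nu<1/2$. There are three planar $\Co^r$
horseshoes whose Lyapunov exponents are all $\log\lambda$ and $\log\nu$,
with the following properties for all $p,q\geq r$.
\begin{enumerate}[(i)]
\item On the first, $\sigma_*(p,q)=\zeta^{r-1}$ for some
$\phi\in\Co^\infty(\G)$.
\item On the second, $\sigma_*(p,q)=\zeta^{r}$ for some
$\phi\in\Co^\infty(U)$.
\item On the third, $\sigma_*(p,q)=\max(\lambda^{-1},\nu)\zeta^{r-1}$ for
$\phi=0$.
\end{enumerate}
\end{thm}

Two questions remain open here. We do not determine $\sigma_*$ for
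non-conformal maps, where Theorem \ref{thm:lower}(i) can fail (Remark
\ref{rem:nc}). Also, our genericity statement concerns the potential: we
do not prove equality for the SRB measure, or for the measure of maximal
entropy, of a generic map.

\section{The functional spaces}\label{sec:spaces}

Fix non-integer exponents $0<p_1\leq p_0<r$, and $q_1>0$ with
$s_1:=p_1+q_1\leq r$. In Sections \ref{sec:spaces} and \ref{sec:dyn},
the constants $C,c>0$ are \emph{universal}: they depend only on these
exponents, on $r$ and on the dimensions. Let $D$ be the closed unit ball
of $\R^{d_s}$.

\subsection{H\"older functions}
We use three classical facts.
\begin{enumerate}[(H1)]
\item A $\Co^\rho$ function on a convex body extends to the whole space,
and its norm is multiplied by a constant independent of the body
(Whitney; see \cite[Ch.~VI]{St}).
\item On $D$ and on $\R\times D$,
$|h|_{\Co^{(1-u)\rho_0+u\rho_1}}\leq
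C|h|_{\Co^{\rho_0}}^{1-u}|h|_{\Co^{\rho_1}}^u$ for $u\in[0,1]$
\cite[Appendix A]{Ho}.
\item Let $p>0$ be a non-integer and let $g:\R\to\C$ be bounded. Suppose
that on each interval of length $\delta\leq\delta_0$, $g$ is within
$K\delta^p$ of a polynomial of degree at most $d$. Then
$|g|_{\Co^p}\leq C_{p,d}(K+\delta_0^{-p}|g|_{\Co^0})$. This is the
description of $\Co^p$ by differences of high order \cite[Ch.~2]{DeL}.
\end{enumerate}
For an interval $I=[t_0,t_0+\delta]$, let $k=\lceil r\rceil$ and
$t_i=t_0+i\delta/k$. Let $l_0,\dots,l_k$ be the Lagrange polynomials of
these nodes. Their sum is $1$, and $|l_i|\leq C$ on $I$.

\begin{lem}\label{lem:lagr}
Let $0<\rho\leq r$, $|\hat h|_{\Co^\rho(\R\times D)}\leq1$ and
$\delta\leq b\leq1$. For $t\in I$ and $y\in D$,
\[
\hat h(t,by)=\sum_{i=0}^kl_i(t)\hat h(t_i,by)+h_t(y),\qquad
|h_t|_{\Co^{\rho'}(D)}\leq Cb^{\rho'}\delta^{\rho-\rho'}
\quad(0\leq\rho'\leq\rho).
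\]
\end{lem}
\begin{proof}
The function $\hat h(t,\cdot)-\sum l_i(t)\hat h(t_i,\cdot)$ is bounded in
$\Co^\rho(D)$. It is $O(\delta^\rho)$ in $\Co^0$, by Taylor's formula in
$t$. By (H2) its $\Co^j$ norm is $O(\delta^{\rho-j})$ for real
$0\leq j\leq\rho$. The substitution $y\mapsto by$ multiplies the seminorm
of order $j$ by $b^j$, and
$b^j\delta^{\rho-j}\leq b^{\rho'}\delta^{\rho-\rho'}$ for $j\leq\rho'$.
\end{proof}

\subsection{Functions of a leaf}
Let $\Sigma$ be the closed unit ball of $\Co^r(D,\R^{d_u})$. We think of
$f\in\Sigma$ as the leaf $\{(f(y),y)\}$. A \emph{family} is an element
$f$ of the closed unit ball of $\Co^r(\R\times D,\R^{d_u})$, and
$f_t=f(t,\cdot)$. A leaf is also regarded as a constant family. For
$\beta:\Sigma\to\C$ and $p\in\{p_0,p_1\}$ set
\[
\norm{\beta}_p=\sup_{f\text{ family}}|t\mapsto\beta(f_t)|_{\Co^p(\R)}.
\]

\begin{lem}\label{lem:pert}
There is $c_1\in(0,1)$ with the following property. Let
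$\norm{\beta}_p\leq1$, let $f$ be a leaf with $|f|_{\Co^r}\leq1/2$, and
let $\eta,\kappa\in(0,1]$.
\begin{enumerate}[(a)]
\item If $|h|_{\Co^r}\leq c_1\kappa$ and
$|h|_{\Co^0}\leq c_1\kappa\eta^r$, then
$|\beta(f+h)-\beta(f)|\leq C\kappa^{\min(1,p)}\eta^p$.
\item If $|h|_{\Co^r}\leq c_1$ and $|h|_{\Co^{r-1}}\leq c_1\eta$, then on
$[-1,1]$ the function $u\mapsto\beta(f+uh)$ is within $C\eta^p$ of a
polynomial of degree less than $p$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Fix a smooth $\xi$ supported in $[-2,2]$ with $\xi(u)=u$ on $[0,1]$.
By (H2), $|h/\kappa|_{\Co^j}\leq Cc_1\eta^{r-j}$ for $0\leq j\leq r$.
Hence $f_t=f+\xi(t/\eta)h/\kappa$ is a family if $c_1$ is small. The
function $g(t)=\beta(f_t)-\beta(f)$ has $\Co^p$ norm at most $2$, and it
vanishes at $0$ and outside $[-2\eta,2\eta]$. We must bound
$g(\kappa\eta)$. If $p<1$, it is at most $2(\kappa\eta)^p$. If $p>1$,
Taylor's formula at $-2\eta$ gives $|g'|\leq C\eta^{p-1}$, so it is at
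most $C\kappa\eta^p$.

(b) We claim that $H(t,y)=(t/\eta)h(y)$ has $\Co^r$ norm at most $Cc_1$
on $[-\eta,\eta]\times D$. Indeed $\partial_tH=h/\eta$ has $\Co^{r-1}$
norm at most $c_1$, and $|H(t,\cdot)|_{\Co^r}\leq c_1$. It remains to
control the variation in $t$ of $\partial_y^jH$, where
$j=\lceil r\rceil-1$. By (H2), $|h|_{\Co^j}\leq Cc_1\eta^{r-j}$, so this
variation is at most
$Cc_1|t-t'|\eta^{r-j-1}\leq Cc_1|t-t'|^{r-j}$. This proves the claim. By
(H1), $f+H$ extends to a family if $c_1$ is small. So
$t\mapsto\beta(f+(t/\eta)h)$ has $\Co^p$ norm at most $1$ on
$[-\eta,\eta]$, and Taylor's formula concludes.
\end{proof}

The next lemma is the core of the upper bounds.

\begin{lem}\label{lem:squeeze}
Let $\hat f$ be bounded in $\Co^r(\R\times D,\R^{d_u})$ by a universal
constant. Let $f_t(y)=a\hat f(t,by)$, where $0<b\leq1$ and $a>0$ is
smaller than a universal constant. On each interval $I$ of length
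$\delta\leq b$, the function $t\mapsto\beta(f_t)$ is within
\[
C(a^p+ab^{r-p})\,\delta^p\norm{\beta}_p
\]
of a polynomial of degree at most $C$.
\end{lem}
\begin{proof}
Assume $\norm{\beta}_p=1$, and put $H_i=f_{t_i}-f_{t_0}$. By Lemma
\ref{lem:lagr},
\[
f_t=f_{t_0}+\sum_{i=1}^kl_i(t)H_i+h_t,\qquad
|h_t|_{\Co^r}\leq Cab^r,\quad|h_t|_{\Co^0}\leq Ca\delta^r.
\]
All leaves below have norm at most $Ca\leq1/2$. Apply Lemma
\ref{lem:pert}(a) with $\kappa=Cab^r/c_1$ and $\eta=\delta/b$. It shows
that removing $h_t$ changes $\beta$ by at most
$C(ab^r)^{\min(1,p)}(\delta/b)^p$. This is $Cab^{r-p}\delta^p$ if $p>1$.
It is at most $Ca^p\delta^p$ if $p<1$, because $r>1$.

Now let $g(u)=\beta(f_{t_0}+\sum u_iH_i)$, on a cube of universal size
containing all the points $(l_i(t))_{i\geq1}$, $t\in I$. We have
$|H_i|_{\Co^r}\leq Ca$. Since $\partial_t\hat f$ is bounded in
$\Co^{r-1}$, we also have $|H_i|_{\Co^{r-1}}\leq Ca\delta$. By Lemma
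\ref{lem:pert}(b), with $\eta$ a large multiple of $a\delta$, the
function $g$ is within $C(a\delta)^p$ of a polynomial of degree less than
$p$ on each segment parallel to an axis.

Let $\Pi_i$ be Lagrange interpolation in $u_i$ at $k+1$ equally spaced
nodes. Then $|(1-\Pi_i)g|\leq C(a\delta)^p$. Since
\[
1-\Pi_1\cdots\Pi_k=\sum_i\Pi_1\cdots\Pi_{i-1}(1-\Pi_i),
\]
$g$ is within $C(a\delta)^p$ of the polynomial $\Pi_1\cdots\Pi_kg$.
Substitute $u_i=l_i(t)$.
\end{proof}

\subsection{The norms}
Let $\B_0$ be the space of maps $\alpha:\Sigma\times\Co^{q_1}(D)\to\C$,
linear in the second variable, for which
\begin{equation}\label{eq:norm}
\norm{\alpha}=\sup_{f\in\Sigma,\ |\vf|_{\Co^{q_1}}\leq1}|\alpha(f,\vf)|
+\sup_{|\vf|_{\Co^{s_1}}\leq1}\norm{\alpha(\cdot,\vf)}_{p_1}
+\norm{\alpha(\cdot,1)}_{p_0}
\end{equation}
is finite. It is a Banach space. The third term is redundant when
$p_0=p_1$; it is there for the measure of maximal entropy. The weak
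seminorm is
\[
|\alpha|_w=\sup\{|\alpha(f,\vf)|:\ |f|_{\Co^r}\leq c_1/2,\
|\vf|_{\Co^{s_1}}\leq1\}.
\]

\begin{lem}\label{lem:compact}
The unit ball of $\B_0$ is totally bounded for $|\cdot|_w$.
\end{lem}
\begin{proof}
The pairs $(f,\vf)$ in the definition of $|\cdot|_w$ form a totally
bounded subset of $\Co^0\times\Co^{q_1}$. On this set the elements of the
unit ball are uniformly bounded. They are uniformly equicontinuous in
$\vf$ by the first term of \eqref{eq:norm}, and in $f$ by Lemma
\ref{lem:pert}(a) with $\kappa=1$. Apply the Arzel\`a--Ascoli theorem.
\end{proof}

\section{The dynamics}\label{sec:dyn}

\subsection{Choice of the exponents}
Fix $\sigma<1$ larger than the bound claimed in Theorem \ref{thm:upper}.
We choose $p_0\leq p$, $p_1$ and $q_1\leq q$, as in Section
\ref{sec:spaces}, such that
\begin{equation}\label{eq:choice}
\max\{Q(p_0,0),\,Q(1,r-p_0),\,Q(p_1,1),\,Q(0,q_1)\}<\sigma.
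\end{equation}

In case (i), let $(p',q')$ realize $R_s$. Both numbers are positive. Take
$p_0=p_1$ slightly smaller than $\min(p,p')$, and $q_1=\min(q,q')$. Then
$s_1\leq s$, and \eqref{eq:choice} holds because $r-p_0\geq q_1$.

In case (ii), let $(p',q')$ realize $R^+$ and let $(p'',q'')$ realize
$R^-$. Both pairs have positive entries, since at an endpoint the two
terms of the maximum differ and moving inwards lowers the larger one.
Take $p_0$ slightly smaller than $\min(p,p'+1)$, and $q_1=\min(q,q''+1)$.
Take $p_1=p_0$ if $p_0\leq p''$, and $p_1$ slightly smaller than $p''$
otherwise. Then $s_1\leq r$ and \eqref{eq:choice} holds.

For $z\in\Lambda$ put $u_N(z)=\|(DT^N|_{E^u(z)})^{-1}\|$,
$v_N(z)=\|DT^N|_{E^s(z)}\|$ and
\[
\Theta_N=\max\{u_N^{p_0},\ u_Nv_N^{r-p_0},\ u_N^{p_1}v_N,\ v_N^{q_1}\}.
\]
We write $S_N$ for Birkhoff sums, and $P_N$ for the pressure of
$S_N\bar\phi+\log\Theta_N$ with respect to $T^N|_\Lambda$. The following
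argument is that of \cite[Section 3]{BT08}.

\begin{lem}\label{lem:press}
$\limsup P_N/N<P+\log\sigma$.
\end{lem}
\begin{proof}
The sequence $\Theta_N$ is submultiplicative, so
$\log\Theta_N\leq j^{-1}S_N\log\Theta_j+C_j$ for each $j$. Average a
maximizing measure for $P_N$ along $N$ iterates of $T$. This gives a
$T$-invariant measure $\mu_N$ with
\[
P_N/N\leq h_{\mu_N}+\int(\bar\phi+j^{-1}\log\Theta_j)\dd\mu_N+C_j/N.
\]
Pass to a weak limit along a subsequence realizing the $\limsup$, using
the upper semicontinuity of entropy. Then let $j\to\infty$. By Kingman's
theorem and the ergodic decomposition, the result is at most $P$ plus the
logarithm of the left side of \eqref{eq:choice}.
\end{proof}

\subsection{Charts and branches}
We choose $N$ large, then $\ve_1$ small, then $\ve_2$ small. Take a
Markov partition of $\Lambda$ for $T^N$ of diameter at most $\ve_2^2$,
and a point $z_i$ in each rectangle. Identify $E^u(z_i)$ and $E^s(z_i)$
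isometrically with $\R^{d_u}$ and $\R^{d_s}$, and set
\[
\Phi_i(x,y)=\exp_{z_i}(\ve_1\ve_2x+\ve_2y).
\]
Let $D^u$ be the closed unit ball of $\R^{d_u}$. For an allowed
transition $e=(i,j)$ write $a=u_N(z_i)$ and $b=2v_N(z_i)$. These numbers
tend to $0$ uniformly as $N\to\infty$.

Keep $N$ and $\ve_1$ fixed, and let $\ve_2\to0$. Since $r>1$ and the
splitting is continuous, $\Phi_j^{-1}T^N\Phi_i$ becomes arbitrarily
$\Co^r$-close, on any given ball and uniformly in $e$, to a linear map
$(x,y)\mapsto(A^{-1}x,By)$ with $\|A\|=a$ and $\|B\|=b/2$. Solve for $x$
by the inverse function theorem. For points of $D^u\times D$ we get
\begin{equation}\label{eq:cross}
T^N\Phi_i(x,y)=\Phi_j(x',y')\iff x=aF_e(x',by),\quad y'=G_e(x',by).
\end{equation}
Here $F_e$ and $G_e$ are defined on $D^u\times D$, and are as close as we
wish in $\Co^r$ to $(x',y)\mapsto Ax'/a$ and $(x',y)\mapsto By/b$.

Let $f$ be a family. The equation $Y=G_e(f(t,Y),y)$ has a unique solution
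$\hat Y(t,y)\in D$, by contraction. Set
$\hat f(t,y)=F_e(f(t,\hat Y(t,y)),y)$. By the implicit function theorem,
\begin{equation}\label{eq:pull}
|\hat Y|_{\Co^r(\R\times D)}+|\hat f|_{\Co^r(\R\times D)}\leq C.
\end{equation}
Define
\[
f^e(t,y)=a\hat f(t,by),\qquad Y^e(t,y)=\hat Y(t,by).
\]
In the charts, $T^N$ sends the point of the leaf $f^e_t$ above $y$ to the
point of $f_t$ above $Y^e(t,y)$. For large $N$ we have
$|f^e|_{\Co^r}\leq c_1/2$.

Let $w^e(t,y)$ be the exponential of $S_N\phi$ at the first of these two
points. When $\iota=0$, we evaluate at the tangent plane of the leaf
$f^e_t$, and $S_N$ refers to the action of $DT$ on $\G$. With
$\phi_i=S_N\bar\phi(z_i)$, we claim that
\begin{equation}\label{eq:weight}
w^e(t,y)=e^{\phi_i}\hat w(t,by),\qquad
|\log\hat w|_{\Co^{s_1}(\R\times D)}\leq1.
\end{equation}
This is trivial if $\phi=0$. Otherwise $S_N\phi$ belongs to $\W^\iota_s$
near $\Lambda$, and $s_1\leq s$. Work in the chart $\exp_{z_i}$. The
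value $\hat w(t,y)$ corresponds to the point
$\ve_2(\ve_1a\hat f(t,y),y/b)$, which is $O_N(\ve_2)$ in $\Co^r$. It also
corresponds to the plane of slope $\ve_1ab\,\partial_y\hat f(t,y)$, which
is $O(\ve_1)$ in $\Co^{r-1}$. Hence
$|\log\hat w|_{\Co^s}\leq C_N(\ve_1+\ve_2)^{\min(1,s)}$, which proves
\eqref{eq:weight}. When $\iota=0$ and $r<2$ the slope is only H\"older,
and this is where we use that $\phi$ is Lipschitz in the plane.

\subsection{The operator and the main inequality}
Let $\B$ be the direct sum of one copy of $\B_0$ for each rectangle, and
define
\[
\Lp_e\alpha(f,\vf)=\alpha(f^e,\,w^e\cdot\vf\circ Y^e),\qquad
(\Lp\alpha)_j=\sum_{e=(i,j)}\Lp_e\alpha_i.
\]

\begin{lem}\label{lem:LY}
There are a universal $C$ and a constant $C_N$ such that, for all
$e=(i,j)$ and $\alpha\in\B_0$,
\[
\norm{\Lp_e\alpha}\leq
Ce^{\phi_i}\Theta_N(z_i)\norm{\alpha}+C_N|\alpha|_w.
\]
\end{lem}
\begin{proof}
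Put $\hat\vf=\hat w\cdot\vf\circ\hat Y$, so that
\[
e^{-\phi_i}\Lp_e\alpha(f_t,\vf)=\alpha(f^e_t,\hat\vf(t,b\,\cdot)).
\]
By \eqref{eq:pull} and \eqref{eq:weight},
$|\hat\vf|_{\Co^\rho}\leq C|\vf|_{\Co^\rho}$ for $\rho\leq s_1$. We treat
the three terms of \eqref{eq:norm} in turn.

\emph{First term.} Let $f$ be a leaf and $|\vf|_{\Co^{q_1}}\leq1$. Let
$\mathcal P$ be the Taylor polynomial of $\hat\vf$ at $0$ of degree
$\lceil q_1\rceil-1$. Then
$|(\hat\vf-\mathcal P)(b\,\cdot)|_{\Co^{q_1}}\leq Cb^{q_1}$ and
$|\mathcal P(b\,\cdot)|_{\Co^{s_1}}\leq C$. This gives the bound
$Cb^{q_1}\norm{\alpha}+C|\alpha|_w$.

\emph{Second term.} Let $f$ be a family and $|\vf|_{\Co^{s_1}}\leq1$. Put
$g(t)=\alpha(f^e_t,\hat\vf(t,b\,\cdot))$, so that $|g|\leq C|\alpha|_w$.
Fix an interval of length $\delta\leq b$. On it, Lemma \ref{lem:lagr}
with $\rho=s_1$ and $\rho'=q_1$ gives
\[
\Big|g(t)-\sum_{m=0}^kl_m(t)\,\alpha(f^e_t,\vf_m)\Big|
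\leq Cb^{q_1}\delta^{p_1}\norm{\alpha},\qquad
\vf_m=\hat\vf(t_m,b\,\cdot).
\]
Write $\vf_m=\vf_m(0)+\tilde\vf_m$. Then $|\vf_m(0)|\leq C$ and
$|\tilde\vf_m|_{\Co^{s_1}}\leq Cb^{\min(1,s_1)}$. Apply Lemma
\ref{lem:squeeze} to $\alpha(\cdot,1)$ with exponent $p_0$, and to
$\alpha(\cdot,\tilde\vf_m)$ with exponent $p_1$. It shows that
$\alpha(f^e_t,\vf_m)$ is within
\[
C\big[(a^{p_0}+ab^{r-p_0})\delta^{p_0}
+b^{\min(1,s_1)}(a^{p_1}+ab^{r-p_1})\delta^{p_1}\big]\norm{\alpha}
\]
of a polynomial of degree at most $C$. We have $p_0\geq p_1$,
$s_1\geq q_1$ and $r-p_1\geq q_1$. So this error is at most
$C\Theta_N(z_i)\delta^{p_1}\norm{\alpha}$, and $g$ is within the same
distance of a polynomial of bounded degree. By (H3),
\[
|g|_{\Co^{p_1}}\leq C\Theta_N(z_i)\norm{\alpha}+Cb^{-p_1}|\alpha|_w.
\]

\emph{Third term.} In case (i) we have $p_0=p_1$, and this term is at
most the second. In case (ii) we have $w^e=1$, so that
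$\Lp_e\alpha(f_t,1)=\alpha(f^e_t,1)$. Lemma \ref{lem:squeeze} and (H3)
give the bound
$C(a^{p_0}+ab^{r-p_0})\norm{\alpha}+Cb^{-p_0}|\alpha|_w$.
\end{proof}

The last step explains the gain for the measure of maximal entropy. The
operator preserves constant test functions. On them, the only error comes
from the leaf, and it carries the extra factor $a$.

\section{Spectral properties and correlations}\label{sec:spec}

We use the standard properties of the coding \cite{Bow}. The subshift
$(\Omega,\hat T)$ of the partition is mixing, and the coding map
$\pi:\Omega\to\Lambda$ preserves pressures. Moreover $\mu=\pi_*\hat\mu$,
where $\hat\mu$ is the Gibbs measure of $S_N\bar\phi\circ\pi$. Put
$Z=e^{NP}$.

\subsection{Quasi-compactness}
\begin{prop}\label{prop:ess}
For large $N$, the operator $\Lp$ is bounded on $\B$ and its essential
spectral radius is smaller than $\sigma^NZ$.
\end{prop}
\begin{proof}
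Let $H_{ij}=e^{\phi_i}\Theta_N(z_i)$ if $(i,j)$ is allowed, and
$H_{ij}=0$ otherwise. Let $\kappa$ be the Perron eigenvalue of $H$, and
choose $x_i>0$ with $\sum_ix_iH_{ij}=\kappa x_j$. The number $\log\kappa$
is the pressure of a locally constant approximation of
$S_N\bar\phi+\log\Theta_N$. Hence $\kappa\leq2e^{P_N}$ when $\ve_2$ is
small.

Give $\B$ the norm $\max_i\norm{\alpha_i}/x_i$. Lemma \ref{lem:LY} yields
\[
\norm{\Lp\alpha}\leq C\kappa\norm{\alpha}+C'\max_i|\alpha_i|_w,
\]
with $C$ universal. By Lemma \ref{lem:compact}, the image of the unit
ball is covered by finitely many balls of radius $3C\kappa$. By
Nussbaum's formula \cite{Nu}, the essential spectral radius is at most
$3C\kappa\leq6Ce^{P_N}$. Lemma \ref{lem:press} concludes.
\end{proof}

From now on $N$ and the charts are fixed. Constants $C$ and
$\theta\in(0,1)$ may depend on them.

\subsection{Distortion}
Let $\gamma=(i_0,\dots,i_m)$ be an allowed path, and let $f$ be a family
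in the chart $i_m$. Pulling $f$ back along $\gamma$ gives a family
$f^\gamma$ in the chart $i_0$. For $0\leq j\leq m$, let $Y_j(t,y)$ be the
second coordinate, in the chart $i_j$, of the $j$-th image under $T^N$ of
the point of $f^\gamma_t$ above $y$. Put $Y^\gamma=Y_m$. Let
$w^\gamma(t,y)$ be the product of the $m$ weights met along this orbit.

\begin{lem}\label{lem:dist}
Uniformly in $\gamma$ and $f$, the map $Y^\gamma$ is bounded in $\Co^r$,
and $\log(w^\gamma Z^{-m}/\hat\mu[\gamma])$ is bounded in $\Co^\rho$ for
each $\rho<s_1$. Two orbits that follow $\gamma$ in the boxes
$\Phi_i(D^u\times D)$ are within $C\theta^{\min(j,m-j)}$ of each other at
time $j$.
\end{lem}
\begin{proof}
We have $Y_{j+1}=\hat Y(t,bY_j)$, where $\hat Y$ and $b$ are those of the
$j$-th transition. If $|bY_j|_{\Co^r}\leq1$, then \eqref{eq:pull} bounds
$|Y_{j+1}|_{\Co^r}$ by a universal constant. Since $b$ is small,
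induction bounds all the $Y_j$.

Let $\Delta_j$ be the distance between two orbits at time $j$, in the
charts. The right sides in \eqref{eq:cross} have small Lipschitz
constants, so $\Delta_j\leq\frac12\max(\Delta_{j-1},\Delta_{j+1})$ for
$0<j<m$. This proves the last assertion. Pulling back a plane of slope at
most $1$ contracts slopes by a factor $Cab\leq1/2$, and depends on the
base point in a H\"older way. So the same estimate, with another
$\theta$, holds for two invariant sequences of such planes along these
orbits.

Apply this to the orbit of $(t,y)$ with its tangent planes, and to the
orbit of some $z\in\pi[\gamma]$ with the planes $E^s$. The logarithm of
the $j$-th weight, minus $S_N\bar\phi(T^{Nj}z)$, is then
$O(\theta^{\min(j,m-j)})$ in $\Co^0$. It is bounded in $\Co^{s_1}$, by
\eqref{eq:weight} and the bound on $Y_j$. By (H2), the sum over $j$ is
bounded in $\Co^\rho$. The Gibbs property
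$\hat\mu[\gamma]\asymp Z^{-m}\exp S_{Nm}\bar\phi(z)$ finishes the proof.
\end{proof}

\subsection{The invariant measure}
For a function $\psi$ and a leaf $f$ in the chart $j$, write
$\psi_f(y)=\psi(\Phi_j(f(y),y))$. With sums over paths of $m$ steps,
define
\begin{align*}
(\alpha^m_\psi)_j(f,\vf)&=Z^{-m}\sum_{\gamma:\,i_m=j}
w^\gamma(0)\,(\vf\psi_f)(Y^\gamma(0)),\\
\ell^m_\psi(\alpha)&=Z^{-m}\sum_\gamma
\alpha_{i_0}(0^\gamma,\,w^\gamma\psi_{0^\gamma}).
\end{align*}
In the first line $w^\gamma$ and $Y^\gamma$ are those of the leaf $f$. In
the second they are those of the zero leaf. Use Lemma \ref{lem:dist}, the
inequalities $p_1,q_1<s_1$, and $\sum_\gamma\hat\mu[\gamma]=1$. We obtain
\[
\|\alpha^m_\psi\|\leq C|\psi|_{\Co^{p_0}},\qquad
\|\ell^m_\psi\|_{\B'}\leq C|\psi|_{\Co^{q_1}},
\]
uniformly in $m$. For the third term of the norm, recall that either
$p_0=p_1$ or $w^\gamma=1$.

Let $\LIM$ be a shift invariant Banach limit. Define
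$\alpha_\psi=\LIM\alpha^m_\psi$ and $\ell_\psi=\LIM\ell^m_\psi$
pointwise. They are linear in $\psi$. They obey the same bounds, because
balls of $\Co^p(\R)$ are convex and closed under pointwise limits.

\begin{lem}\label{lem:corr}
There is $c>0$ such that, for all $n\geq0$,
\[
\ell_{\psi_2}(Z^{-n}\Lp^n\alpha_{\psi_1})
=c\int\psi_1\cdot\psi_2\circ T^{Nn}\dd\mu.
\]
\end{lem}
\begin{proof}
For a path $\gamma$, let $(z^\gamma_j)$ be the orbit that starts at $y=0$
and ends on the zero leaf, and let $W(\gamma)$ be its total weight. The
functional $\ell^{m'}_{\psi_2}\circ\Lp^n$ is a finite sum of evaluations,
so it commutes with $\LIM_m$. Hence the left side equals
\begin{equation}\label{eq:lim}
\LIM_{m'}\LIM_mZ^{-(m+n+m')}\sum_\gamma
W(\gamma)\psi_1(z^\gamma_0)\psi_2(z^\gamma_n),
\end{equation}
where the paths are indexed by $[-m,n+m']$.

Let $\hat\mu_{m,m'}$ be the measure with density
$Z^{-(m+m')}W(\gamma)/\hat\mu[\gamma]$ with respect to $\hat\mu$ on each
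cylinder $[\gamma]$ indexed by $[-m,m']$. By Lemma \ref{lem:dist}, this
density lies in $[C^{-1},C]$. So the measure
$\hat\mu_\infty=\LIM_{m'}\LIM_m\hat\mu_{m,m'}$, defined on continuous
functions, is equivalent to $\hat\mu$. It is invariant, since
$\hat T_*\hat\mu_{m,m'}=\hat\mu_{m+1,m'-1}$. By ergodicity,
$\hat\mu_\infty=c\hat\mu$.

Finally, by Lemma \ref{lem:dist}, the points $z^\gamma_0$ and
$z^\gamma_n$ are within $C\theta^{\min(m,m')}$ of $\pi\omega$ and
$T^{Nn}\pi\omega$, for all $\omega\in[\gamma]$. So \eqref{eq:lim} is the
integral of $(\psi_1\cdot\psi_2\circ T^{Nn})\circ\pi$ against
$\hat\mu_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Proposition \ref{prop:ess}, $Z^{-1}\Lp$ is the direct sum of an
operator $M_0$ on a finite dimensional space $F_0$ and of an operator
with spectral radius less than $\sigma^N$. Lemma \ref{lem:corr} then
gives \eqref{eq:exp} for $T^N$ and $\sigma^N$, with maps
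$\tau^0_1,\tau^0_2$ continuous for the $\Co^{p_0}$ and $\Co^{q_1}$ norms
near $\Lambda$.

Composition with $T^j$ preserves $\Co^{q_1}$. So we obtain
\eqref{eq:exp} for $T$ with $F=F_0^N$ and
\begin{gather*}
M(v_0,\dots,v_{N-1})=(M_0v_{N-1},v_0,\dots,v_{N-2}),\\
\tau_1=(\tau_1^0,0,\dots,0),\qquad
\tau_2(\psi)v=\sum_j\tau^0_2(\psi\circ T^j)v_j.
\end{gather*}
Restrict $F$ to the span of the vectors $M^n\tau_1(\psi)$, and divide by
the common kernel of the forms $\tau_2(\psi)M^n$. Since $\mu$ is mixing
and $\sigma<1$, we have
$\tau_2(\psi_2)M^n\tau_1(\psi_1)\to\mu(\psi_1)\mu(\psi_2)$. Thus $M^n$
now converges to an operator of rank one. This gives the assertion on the
spectrum of $M$.

It remains to check that $R_*<R_r$. Let $p'+q'=r$ with
$Q(p',0)=Q(0,q')=R_r$. In the minimum defining $R^+$, use the pair
$(p'-1+\ve,q'-\ve)$ with $\ve$ small if $p'\geq1$, and the pair $(0,r-1)$
if $p'<1$. Strict monotonicity of $Q$ gives $R^+<R_r$. The proof for
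$R^-$ is symmetric.
\end{proof}

\section{Optimality of the bounds}\label{sec:opt}

In this section $T$ is conformal, with ratios $e^{\chi^u(x)}$ on $E^u$
and $e^{-\chi^s(x)}$ on $E^s$. Then $P+\log Q(p,q)$ is the pressure of
$\bar\phi-p\chi^u-q\chi^s$. By \eqref{eq:exp}, every matrix of
correlations at time $n$ is within $O(\sigma^n)$ of a matrix of rank at
most $\dim F$. We shall construct matrices that are far from having small
rank.

\subsection{Cylinders and bump functions}
Fix a small $\ve_0>0$, and a Markov partition for $T$ of diameter less
than $\ve_0$. For a word $w$ indexed by an interval $I\subset\Z$, let
$[w]\subset\Lambda$ be its cylinder. Let $[w]^+$ be the set of points of
$\Lambda$ that stay within $\ve_0$ of the orbit of some point of $[w]$ at
all times in $I$. For a union $G$ of such cylinders, $G^+$ is the union
of the sets $[w]^+$.

We recall three properties of equilibrium states \cite{Bow,Ru78,PP}. The
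constants in them are locally uniform in the H\"older potential.
\begin{itemize}
\item Cylinders and small dynamical balls over $I$ have measure
comparable to $\exp\sum_{j\in I}(\bar\phi-P)(T^jx)$, for any of their
points $x$. This quantity decays exponentially in $\#I$.
\item Correlations of H\"older functions decay exponentially.
\item If $\mu_t$ is the equilibrium state of $\bar\phi+tg$, and $g,\Psi$
are H\"older, then
\begin{equation}\label{eq:der}
\frac{\rm d}{{\rm d}t}\mu_t(\Psi)
=\sum_{j\in\Z}\Cov_{\mu_t}(\Psi,g\circ T^j).
\end{equation}
\end{itemize}
The first property implies that, for words $w,w'$ indexed by $I,I'$,
\begin{equation}\label{eq:inter}
\mu([w]^+\cap[w']^+)\leq C\theta^{\#(I'\setminus I)}\mu[w].
\end{equation}
Indeed, if $I\cup I'$ is an interval, the intersection lies in one
dynamical ball over it. Otherwise, sum over the cylinders indexed by the
gap. We write $w*w'$ for two words joined by a connecting word of fixed
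length. Then $\mu[w*w']\asymp\mu[w]\mu[w']$.

Let $G$ be a union of cylinders indexed by $[-m_1,m_2]$. Suppose that
$S_{m_2}\chi^u\leq L$ and $S_{m_1}\chi^s\circ T^{-m_1}\leq L$ on $G$. By
the local product structure and bounded distortion along stable and
unstable leaves, each point of $\Lambda$ within $ce^{-L}$ of $G$ belongs
to $G^+$. Mollification therefore gives a smooth function $g$ with
\begin{equation}\label{eq:bump}
1_G\leq g\leq1_{G^+}\ \text{ on }\Lambda,\qquad
|g|_{\Co^\rho}\leq C_\rho e^{\rho L}\quad(\rho\geq0).
\end{equation}
We call $g$ a \emph{bump for $G$ at level $L$}.

Fix $p>0$ and $\ve>0$, and let $\mu^+$ be the equilibrium state of
$\bar\phi-p\chi^u$. For large $L$ let
$n_+=\lfloor L/\mu^+(\chi^u)\rfloor$. Let $\mathcal V_+$ be the set of
words of length $n_+$ on whose cylinders
$|S_{n_+}\chi^u-L|\leq\ve L$. By the ergodic theorem and bounded
distortion, these cylinders have total $\mu^+$-measure at least $1/2$.
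Since $\mu[w]\asymp\mu^+[w]\exp(pS_{n_+}\chi^u)Q(p,0)^{n_+}$, we get
\begin{equation}\label{eq:words}
\sum_{w\in\mathcal V_+}\mu[w]\geq ce^{p(1-\ve)L}Q(p,0)^{n_+}.
\end{equation}
Given $q>0$, define $n_-$ and $\mathcal V_-$ in the same way from
$\bar\phi-q\chi^s$. They satisfy \eqref{eq:words} with $q$ and $Q(0,q)$.

\subsection{The role of the observables}
\begin{proof}[Proof of Theorem \ref{thm:lower}(i)]
Assume \eqref{eq:exp}, and take $J>\dim F$. By expansivity, there are
words $A_1,\dots,A_J$, indexed by some $[-k,k]$, whose sets $[A_i]^+$ are
disjoint. Fix a bump $\psi'_i$ for each $[A_i]$.

Let $G_i$ be the union of the cylinders $[w*A_i]$, $w\in\mathcal V_+$,
where $w$ starts at time $0$ and $A_i$ is centered at time $n=n_++O(1)$.
Let $\psi_i$ be $e^{-p(1+\ve)L}$ times a bump for $G_i$ at level
$(1+\ve)L+O(1)$. Then $|\psi_i|_{\Co^p}\leq C$.

The matrix $(\int\psi_i\cdot\psi'_j\circ T^n\dd\mu)_{i,j}$ is diagonal.
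By \eqref{eq:words}, its diagonal entries are at least
$ce^{-2p\ve L}Q(p,0)^n$. By \eqref{eq:exp}, it is within $C\sigma^n$ of a
singular matrix. Letting $L\to\infty$ and then $\ve\to0$, we find
$\sigma\geq Q(p,0)$. The same argument for $T^{-1}$ gives
$\sigma\geq Q(0,q)$.
\end{proof}

\subsection{The role of the potential}
\begin{lem}\label{lem:kick}
Let $\bar\phi$ be H\"older, $s>0$ and $J\geq1$. There is $C_0$ with the
following property. For each small $\ve>0$ and all large $L$, there are
an integer $n\geq L/C_0$ and smooth real functions
$g,\psi_1,\dots,\psi_J$ such that
\[
|g|_{\Co^s}=O(1/L),\qquad
|\psi_i|_{\Co^\rho}\leq C_\rho e^{C_0\rho\ve L}\quad(\rho\geq0),
\]
and all the singular values of the matrix
\[
\Delta=\Big(\int\psi_i\cdot\psi_{i'}\circ T^n
\dd(\mu_{\bar\phi+g}-\mu_{\bar\phi})\Big)_{i,i'\leq J}
\]
are at least $e^{-C_0\ve L}R_s^n$.
\end{lem}
\begin{proof}
\emph{First step: the construction.} Choose $p,q>0$ with $p+q=s$ and
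$Q(p,0)=Q(0,q)=R_s$. Fix non-periodic points $x_1,\dots,x_J$ of $\Lambda$
on distinct orbits. Let $k=\lfloor\ve L\rfloor$, and let $A_i$ be a word
indexed by $[-k,k]$ with $x_i\in[A_i]$. Let $\psi_i$ be a bump for
$[A_i]$ at level $Ck$.

Let $G_i$ be the union of the cylinders
\[
[A_i*w_-*w_+*A_i],\qquad w_\pm\in\mathcal V_\pm,
\]
indexed by $[-k,n+k]$, where $n=n_-+n_++2k+O(1)$. Let $n_0$ be the time
at which $w_+$ starts. The set $T^{n_0}G_i$ has a bump $\tilde g_i$ at
level $L'=(1+C\ve)L$. Put $g_i=\tilde g_i\circ T^{n_0}$, so that
$1_{G_i}\leq g_i\leq1_{G_i^+}$ on $\Lambda$. Define
\[
\Gamma=L^{-1}e^{-sL'}\min_i\mu(G_i),\qquad
g=\Gamma\sum_i\tilde g_i/\mu(G_i).
\]
By \eqref{eq:bump}, $|g|_{\Co^s}=O(1/L)$ and $|g|_{\Co^0}=O(e^{-sL})$. By
\eqref{eq:words} and its counterpart,
$\mu(G_i)\geq e^{sL-C\ve L}R_s^n$. Hence $\Gamma\geq e^{-C\ve L}R_s^n$.

\emph{Second step: the covariances.} Let $\mu_t$ be the equilibrium state
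of $\bar\phi+tg$, for $0\leq t\leq1$. It is uniformly comparable to $\mu$
on cylinders of length $O(L)$, since $L|g|_{\Co^0}\to0$. Put
$\Psi_{ii'}=\psi_i\cdot\psi_{i'}\circ T^n$. By \eqref{eq:der} and
invariance,
\begin{equation}\label{eq:Delta}
\Delta_{ii'}=\Gamma\int_0^1\sum_{m=1}^J\sum_{j\in\Z}
\frac{\Cov_{\mu_t}(\Psi_{ii'},g_m\circ T^j)}{\mu(G_m)}\dd t.
\end{equation}
The functions $\Psi_{ii'}$ and $g_m$ have H\"older norms at most $e^{CL}$
on $\Lambda$, and $\mu(G_m)\geq e^{-CL}$. By exponential mixing, the
terms with $|j|>C_1L$ contribute $o(\Gamma)$ if $C_1$ is large. For the
other $j$, the product of the means is at most $C\theta^k\mu(G_m)$. These
products also contribute $o(\Gamma)$ in total.

We are left with $I_j=\int\Psi_{ii'}\cdot g_m\circ T^j\dd\mu_t\geq0$. The
function $g_m\circ T^j$ constrains the orbit during $[j-k,j+n+k]$. One of
the intervals $[-k,k]$ and $[n-k,n+k]$ has at least $\min(|j|,k)$
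elements outside this window. So \eqref{eq:inter} gives
\[
I_j\leq C\theta^{\min(|j|,k)}\mu(G_m).
\]
For a fixed integer $K$, the terms with $K<|j|\leq C_1L$ therefore
contribute $O(\theta^K\Gamma)+o(\Gamma)$.

Now let $|j|\leq K$. If the integrand of $I_j$ is nonzero at $x$, then
$x\in[A_i]^+$ and $T^nx\in[A_{i'}]^+$, while $T^jx$ and $T^{n+j}x$ belong
to $[A_m]^+$. As $L\to\infty$, the set $[A_i]^+$ shrinks to $x_i$. For
large $L$ this forces $T^jx_i=x_m=T^jx_{i'}$, that is, $j=0$ and
$i=i'=m$. In that case $I_0\geq\mu_t(G_i)\geq c\mu(G_i)$.

\emph{Conclusion.} The matrix $\Delta$ is the sum of a diagonal matrix
with entries at least $c\Gamma$ and of an error
$O(\theta^K\Gamma)+o(\Gamma)$. Neither $c$ nor the constant in $O(\cdot)$
depends on $K$. Take $K$ large, and then $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(ii)]
For positive integers $\rho,J,K$ and rational $\sigma>0$, let
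$\mathcal E$ be the set of $\phi\in\W$ with the following property. For
all $n$, and all $\psi_1,\dots,\psi_{2J+1}$ in the unit ball of
$\Co^\rho$, the matrix $(\int\psi_i\cdot\psi_{i'}\circ T^n\dd\mu)$ is
within $K\sigma^n$ of a matrix of rank at most $J$. This set is closed,
because $\mu$ depends continuously on $\phi$.

Suppose that $\phi$ is interior to $\mathcal E$ and that
$R_s(\phi)>\sigma$. Apply Lemma \ref{lem:kick} with $2J+1$ functions. For
large $L$, both $\phi$ and $\phi+g$ belong to $\mathcal E$. So $\Delta$
is within $Ce^{2C_0\rho\ve L}\sigma^n$ of a matrix of rank at most $2J$.
It follows that
\[
(R_s/\sigma)^n\leq Ce^{(2\rho+1)C_0\ve L}.
\]
Since $n\geq L/C_0$, this is false for small $\ve$ and large $L$.

Hence $\mathcal E\cap\{R_s>\sigma\}$ is nowhere dense. Every $\phi$ such
that $\sigma_*(p,q)<R_s$ for some $p,q$ belongs to one of these countably
many sets. Together with (i) and Theorem \ref{thm:upper}, this proves the
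statement.
\end{proof}

\begin{rem}\label{rem:nc}
Conformality cannot be dropped. Let $T$ be an automorphism of the
three-torus with characteristic polynomial $x^3-5x^2+6x-1$, and let
$\phi=0$. There are two expanding eigenvalues $\lambda_2>\lambda_1>1$.
Liouville's inequality gives $|T^{*n}l|\geq c\lambda_2^n|l|^{-2}$ for
$l\in\Z^3\setminus\{0\}$. For $q>2p+3$, Fourier series then yield
$\sigma_*(p,q)\leq\lambda_2^{-p}<\lambda_1^{-p}=Q(p,0)$.
\end{rem}

\section{Examples}

We prove Theorem \ref{thm:ex}. The upper bounds come from Theorem
\ref{thm:upper}. For the lower bounds we realize symbolic models through
Whitney's theorem, an idea taken from \cite{Je}. We use the following
observation. If
\begin{equation}\label{eq:nopole}
cn^{-2}R^n\leq c_n=o(R^n)
\end{equation}
for a correlation $c_n$ of two smooth observables, then
$\sigma_*(p,q)\geq R$ for all $p,q$. Otherwise $\sum c_nz^n$ would be
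meromorphic in a disk of radius larger than $1/R$. By the upper estimate
it would have no pole in $|z|\leq1/R$, contradicting the lower estimate.

\subsection{A family of horseshoes}
Let $\hat T$ now be the shift on $\{-1,1\}^\Z$. Use the distance
$d(\omega,\omega')=\max(\lambda^{-n_+},\nu^{n_-})$, where $n_+$ and $n_-$
are the smallest $j\geq0$ such that $\omega_j\neq\omega'_j$ and
$\omega_{-1-j}\neq\omega'_{-1-j}$ respectively. Put
$y(\omega)=\sum_{j\geq0}\nu^j\omega_{-1-j}$. Suppose that $V,V'$ are
functions of size $O(\ve)$ such that, with $d=d(\omega,\omega')$,
\begin{equation}\label{eq:jet}
\begin{split}
|V(\omega')-V(\omega)-V'(\omega)(y(\omega')-y(\omega))|&\leq C\ve d^r,\\
|V'(\omega')-V'(\omega)|&\leq C\ve d^{r-1}.
\end{split}
\end{equation}
Define
\[
x(\omega)=\sum_{j\geq0}\lambda^{-j}(\omega_j+V(\hat T^j\omega)).
\]
When $V=0$, the map $\pi=(x,y)$ is bi-Lipschitz, because $\lambda>2$ and
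$\nu<1/2$. In general, the terms containing $V$ change
$x(\omega)-x(\omega')$ by at most
\[
C\ve\sum_{j\leq n_+}\lambda^{-j}(\lambda^{-r(n_+-j)}+\nu^{n_-})
+C\ve\lambda^{-n_+}\leq C\ve d,
\]
since $r>1$. So $\pi$ is bi-Lipschitz for small $\ve$. Let $\Lambda$ be
its image.

By \eqref{eq:jet} and Whitney's theorem, $V$ extends to a $\Co^r$
function on $\R^2$ with $\partial_xV=0$ and $\partial_yV=V'$ on
$\Lambda$. Extend $\omega_0$ to a locally constant function near
$\Lambda$, and set
\[
T(x,y)=\big(\lambda(x-\omega_0-V(x,y)),\ \omega_0+\nu y\big).
\]
Then $T\pi=\pi\hat T$. On $\Lambda$, the differential $DT$ is triangular
with diagonal $(\lambda,\nu)$. So $T$ is a diffeomorphism near $\Lambda$,
the set $\Lambda$ is hyperbolic, and $Q(p,q)=\lambda^{-p}\nu^q$. The set
$\Lambda$ is locally maximal, since the full shift has the shadowing
property.

Let $m(n)=\lfloor n\log\zeta/\log\nu\rfloor$, so that
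$\nu^{m(n)}\asymp\lambda^{-(n-m(n))}\asymp\zeta^n$. Put
$J_n=\ve n^{-2}\zeta^{sn}$. Suppose that $v_n$ depends only on
$\omega_{-m(n)},\dots,\omega_{n-m(n)}$ and that $|v_n|\leq2J_n$. Then
$v_n(\omega)=v_n(\omega')$ as soon as $\zeta^n\geq Cd(\omega,\omega')$.
Summing over the remaining $n$, we find that \eqref{eq:jet} holds in the
following two situations.
\begin{enumerate}[(A)]
\item $s=r$, $V=\sum_{n\geq1}v_n$ and $V'=0$.
\item $s=r-1$, $V=\sum_{n\geq1}v_n\sum_{j\geq m(n)}\nu^j\omega_{-1-j}$
and $V'=\sum_{n\geq1}v_n$.
\end{enumerate}

\subsection{The measure of maximal entropy}
Take (A) with $v_n=J_n\omega_{-m(n)}\omega_{n-m(n)}$. Under the measure
of maximal entropy the $\omega_j$ are independent and centered. For
$n\geq1$, only one term of the series for $x$ correlates with
$\omega_0\omega_n$, and
\[
\int(\omega_0x)\cdot\omega_0\circ T^n\dd\mu
=J_n\lambda^{-m(n)}\asymp n^{-2}(\lambda^{-1}\zeta^{r-1})^n.
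\]
By \eqref{eq:nopole}, this proves (iii) when $\lambda^{-1}\geq\nu$.
Otherwise, apply the construction to $(\nu^{-1},\lambda^{-1})$ and take
the inverse map.

\subsection{Smooth potentials}
Let $G_n=\frac12(1+\omega_0\sum_{j=1}^nJ_j\omega_j)$ and $G=\lim G_n$.
Take $v_n=\log(G_n/G_{n-1})\circ\hat T^{-m(n)}$. Then $\sum v_n$ is
cohomologous to $\log(2G)$. Under its equilibrium state $\mu$, the
conditional law of $\omega_0$ given $\omega_1,\omega_2,\dots$ is $G$
\cite{Wa}. Hence $c_n=\int\omega_0\omega_n\dd\mu$ satisfies
\[
c_n=J_n+\sum_{j\geq1,\ j\neq n}J_jc_{|n-j|}\qquad(n\geq1).
\]
For small $\ve$, the right side is an order preserving contraction, both
for the supremum norm and for the norm $\sum_n\zeta^{-sn}|c_n|$.
Iterating from $0$, we get $c_n\geq J_n$ and
$\sum\zeta^{-sn}c_n<\infty$. So \eqref{eq:nopole} holds with $R=\zeta^s$.

It remains to show that $\sum v_n$ is cohomologous to a smooth potential.
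In situation (A) it equals $x-\lambda^{-1}x\circ T-\omega_0$. We take
$\phi=(1-\lambda^{-1})x-\omega_0$, which proves (ii).

In situation (B), write $E^s=\R\cdot(e,1)$. Invariance of $E^s$ reads
$V'=e-\nu\lambda^{-1}e\circ T$. We take for $\phi$ a smooth function on
$\G$ that equals $(1-\nu\lambda^{-1})u$ on the line $\R\cdot(u,1)$
whenever $|u|\leq\sup|e|$. This proves (i).\qed

\end{document}
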